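\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath}
\usepackage{mathtools}
\usepackage{amssymb}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\hgt}{ht}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[A power saving for integral points]{A power saving for integral points on the congruent number curves}
\author{Claude}
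\date{Autonomous unpublished manuscript}
\keywords{elliptic curve, quadratic twist, integral point, linear forms in logarithms}

\begin{document}
\begin{abstract}
We prove that the curves $\E_D:y^2=x^3-D^2x$ with $D\leq N$ positive and squarefree have $O(N^{2/3+\epsilon})$ non-torsion integral points altogether, improving Chan's bound $O(N(\log N)^{-1/4+\epsilon})$. The proof combines simultaneous linear forms in logarithms, the quadratic large sieve, and a recent theorem on smooth shifted primes. With the theorem of Baker and Harman in place of the last input, the exponent is $0.708$. We also show that Vojta's conjecture gives the optimal exponent $1/2$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f\in\Z[x]$ be a monic cubic with distinct roots. For a positive squarefree integer $D$, take the model
\[E_D:y^2=D^3f(x/D)\]
of the quadratic twist of $y^2=f(x)$ by $D$. An integer root of $f$ gives an integral point of order $2$ on every twist, so we leave such points out and put
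\begin{align*}
E_D^*(\Z)&\coloneqq\{(x,y)\in\Z^2:y^2=D^3f(x/D),\ y\neq0\},\\
\D_N&\coloneqq\{1\leq D\leq N:D\text{ squarefree}\}.
\end{align*}
For $f=x^3-x$ the twists are the congruent number curves
\[\E_D:y^2=x^3-D^2x,\]
and $\E_D^*(\Z)$ is the set of non-torsion integral points. A single curve has few of them. Indeed $\#\E_D^*(\Z)\ll 3.8^{\rank\E_D(\Q)}$ by~\cite{Cintegral}, and a $2$-descent bounds the rank linearly in the number of primes dividing $2D$, so
\begin{equation}\label{eq:pointwise}
\#\E_D^*(\Z)\ll_\epsilon D^{\epsilon}.
\end{equation}

Chan~\cite[Conjecture~1.1]{Chan}, adapting a conjecture of Granville~\cite{Granville}, predicted that about $N^{1/2}$ of the twists with $D\in\D_N$ have such a point. By~\eqref{eq:pointwise}, the prediction for the exponent can be stated as follows.
\begin{conjecture}\label{conj:half}
We have $\sum_{D\in\D_N}\#\E_D^*(\Z)=N^{\frac12+o(1)}$.
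\end{conjecture}
In the same paper Chan showed that the average of $\#\E_D^*(\Z)$ tends to zero.
\begin{theorem}[{Chan~\cite[Theorem~1.3]{Chan}}]\label{thm:chan}
For every $\epsilon>0$, the sum in Conjecture~\ref{conj:half} is $O(N(\log N)^{-\frac14+\epsilon})$.
\end{theorem}
Browning and Chan~\cite{BC} proved the lower bound in Conjecture~\ref{conj:half}, and obtained savings of a power of $\log N$ in other families. When $f$ splits over $\Q$ their upper bound is $N(\log N)^{-1/8+\epsilon}$. See Choi~\cite{Choi} for further work on moments, and Le Boudec~\cite{LeBoudec} for points of small height. For the model $Dy^2=f(x)$ with $f$ reducible, Matschke and Mudigonda~\cite{MM} deduced from the $abc$ conjecture that at most $N^{2/3+o(1)}$ twists have an integral point with $y\neq0$. That model sees only the points of $E_D^*(\Z)$ with $D\mid x$.

Our main result replaces the logarithmic saving in Theorem~\ref{thm:chan} by a power of $N$.
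\begin{theorem}\label{thm:main}
For every $\epsilon>0$,
\[\sum_{D\in\D_N}\#\E_D^*(\Z)\ll_\epsilon N^{\frac23+\epsilon}.\]
\end{theorem}

One ingredient comes from a recent preprint, so we keep track of its role. Call $\delta>0$ \emph{admissible} if, as $Y\to\infty$, there are $Y^{1-o(1)}$ primes $p\leq Y$ such that $p-1$ has no prime factor exceeding $Y^\delta$. We prove the following.
\begin{theorem}\label{thm:delta}
Suppose that $f$ splits over $\Q$, and let $\delta\leq\frac13$ be admissible. Then for every $\epsilon>0$,
\[\sum_{D\in\D_N}\#E_D^*(\Z)\ll_{f,\delta,\epsilon}N^{\theta+\epsilon},\qquad\text{where }\theta\coloneqq\frac{2-\delta}{3-2\delta}.\]
\end{theorem}
A theorem of OpenAI~\cite{OpenAI} states that for each fixed $\delta>0$ there are at least $x^{1-o(1)}$ primes $2x<p\leq5x$ such that $p-1$ has no prime factor exceeding $x^\delta$. Thus every $\delta>0$ is admissible, and Theorem~\ref{thm:main} follows on letting $\delta\to0$. This is our only use of~\cite{OpenAI}. Baker and Harman~\cite[Theorem~1]{BH} showed that $\delta=0.2961$ is admissible, so refereed results alone give
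\[\sum_{D\in\D_N}\#E_D^*(\Z)\ll_f N^{0.708}\]
for every $f$ that splits over $\Q$.

From~\eqref{eq:pointwise}, and from the map $(x,y)\mapsto(Dx,D^2y)$ between the two models, we obtain two consequences. The second removes the $abc$ conjecture from the split case of the bound of Matschke and Mudigonda.
\begin{corollary}
Let $\epsilon>0$ and $k>0$. Then
\[\sum_{D\in\D_N}(\#\E_D^*(\Z))^k\ll_{\epsilon,k}N^{\frac23+\epsilon}.\]
If $f$ splits over $\Q$, then $Dy^2=f(x)$ has an integral solution with $y\neq0$ for only $O_{f,\epsilon}(N^{\frac23+\epsilon})$ values of $D\in\D_N$.
\end{corollary}

We do not prove Conjecture~\ref{conj:half} unconditionally. We do deduce it from Vojta's conjecture for rational points, and here no condition on $f$ is needed.
\begin{theorem}\label{thm:vojta}
Assume Conjecture~\ref{conj:vojta}. Then for every $f$ and every $\epsilon>0$,
\[\sum_{D\in\D_N}\#E_D^*(\Z)\ll_{f,\epsilon}N^{\frac12+\epsilon}.\]
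In particular Conjecture~\ref{conj:half} holds.
\end{theorem}
Formal proofs of inequalities of $abc$ type have recently been announced (see the account in~\cite[Section~1.2]{Chudnovsky}). We have not examined them, and we treat Conjecture~\ref{conj:vojta} as a hypothesis. Theorems~\ref{thm:main} and~\ref{thm:delta} use no inequality of this type.

The proof of Theorem~\ref{thm:delta} runs as follows. In Section~\ref{sec:descent} we write $x/D=a/b$ and $a-e_ib=d_ix_i^2$, where the $e_i$ are the roots of $f$ and $|bd_1d_2d_3|\ll N$. Section~\ref{sec:small} counts the solutions of logarithmic height below $N^\epsilon$ by elementary means. The larger solutions are the main difficulty, since Baker's method allows the logarithmic height to be a power of $N$. Each of them gives a very small linear form in logarithms of numbers from two real quadratic fields. In Section~\ref{sec:logs} we show that a bounded number of independent forms of this kind cannot outnumber the fields involved. Playing several solutions against each other through simultaneous linear forms is an idea found in Loxton's work on perfect powers~\cite{Loxton}. We choose generators so that each field costs at most one factor of its regulator, and a similar economy appears in work of Pasten~\cite{Pasten}. In Section~\ref{sec:graph} we view solutions as edges between fields, and deduce that there are hardly more solutions than fields.

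This suffices when the $d_i$ have equal size. When $d_3$ is much the largest, we fix $b,d_1,d_2$ and are left with a Pell equation. Its solutions fall into very few classes modulo all of a large set of primes $p$ with $p-1$ smooth, as in Erd\H{o}s's approach to Carmichael numbers~\cite{Erdos}. Each class prescribes the symbols $\leg{d_3}{p}$, and a large sieve argument in the manner of Linnik~\cite{Linnik} leaves few choices for $d_3$. We set up the sieve in Section~\ref{sec:sieve}, treat the exceptional triples $(b,d_1,d_2)$ in Section~\ref{sec:nongeneric}, and finish in Section~\ref{sec:generic}. Section~\ref{sec:vojta} contains the proof of Theorem~\ref{thm:vojta}.

\section{Descent to simultaneous Pell equations}\label{sec:descent}
Throughout, $0<\epsilon<\frac12$ is fixed and $N$ is sufficiently large. Implied constants may depend on $f$, $\delta$ and $\epsilon$, except that the one in $N^{O(\epsilon)}$ is absolute.

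Let $D\in\D_N$ and $(x,y)\in E_D^*(\Z)$. Put $g=\gcd(x,D)$, $x=ga$ and $D=gb$, so that $b$ is positive, squarefree and coprime to $a$. With $F(a,b)\coloneqq b^3f(a/b)$ we have $y^2=g^3F(a,b)$. As $g$ is squarefree, $g^2\mid y$, and so
\begin{equation}\label{eq:descent}
F(a,b)=gz^2,\qquad bg=D\leq N,
\end{equation}
for some positive integer $z$. We call a pair $P=(a,b)$ arising in this way a \emph{solution}, and write $m=\max\{|a|,b\}$ for its height. Since $g$ is the squarefree part of $F(a,b)$, a solution determines $D$, $x$ and $|y|$. It therefore suffices to count solutions.

From now until the end of Section~\ref{sec:generic}, let $f=(x-e_1)(x-e_2)(x-e_3)$ with $e_i\in\Z$, and put
\[(c_1,c_2,c_3)\coloneqq(e_2-e_3,\,e_3-e_1,\,e_1-e_2),\qquad\Delta\coloneqq2|c_1c_2c_3|.\]
For each solution write
\begin{equation}\label{eq:di}
a-e_ib=d_ix_i^2\qquad(i=1,2,3),
\end{equation}
with $d_i$ squarefree and $x_i\geq1$. These three numbers are coprime to $b$, and the greatest common divisor of any two divides $\Delta$. Hence $b|d_1d_2d_3|\leq\Delta^2N$. Eliminating $a$ and $b$ gives
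\begin{equation}\label{eq:conic}
c_1d_1x_1^2+c_2d_2x_2^2+c_3d_3x_3^2=0.
\end{equation}

Fix powers of two $B,A_1,A_2,A_3\geq1$, and let $\cS$ be the set of solutions with
\[B\leq b<2B,\qquad A_i\leq|d_i|<2A_i\quad(i=1,2,3).\]
Only $O((\log N)^4)$ such sets are non-empty, so Theorem~\ref{thm:delta} reduces to
\begin{equation}\label{eq:goal}
\#\cS\ll N^{\theta+O(\epsilon)}.
\end{equation}
Note that $\theta\geq\frac23$. After permuting the $e_i$ we may assume that
\begin{equation}\label{eq:sizes}
A_1\leq A_2\leq A_3,\qquad BG\ll N,\qquad\text{where }G\coloneqq A_1A_2A_3.
\end{equation}

We attach to a solution the vector $\mathbf v\in\R^3$ with $v_i=\sqrt{|a-e_ib|/m}$. The next lemma is a gap principle for these vectors.
\begin{lemma}\label{lemma:gap}
Let $P\neq P'$ be solutions with the same $(d_1,d_2,d_3)$. Then the integer $I=\sum_ic_id_ix_ix_i'$ is non-zero, and
\[|I|\ll\sqrt{mm'}\,|\mathbf v-\mathbf v'|^2.\]
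\end{lemma}
\begin{proof}
If $I=0$, then $(x_i)$ and $(x_i')$ span a totally isotropic subspace for the non-degenerate ternary form in~\eqref{eq:conic}, so they are proportional. Then $(a,b)$ and $(a',b')$ are proportional by~\eqref{eq:di}, and hence equal. So $I\neq0$. Let $s_i$ be the sign of $d_i$. By~\eqref{eq:conic} we have $\sum c_is_iv_i^2=\sum c_is_iv_i'^2=0$, and therefore
\[I=\sqrt{mm'}\sum_ic_is_iv_iv_i'=-\frac12\sqrt{mm'}\sum_ic_is_i(v_i-v_i')^2.\qedhere\]
\end{proof}

\section{Solutions of small height}\label{sec:small}
We begin with two estimates in a dyadic range of heights. The first is a variant of the usual lattice argument for points on conics (compare~\cite{HBconic}).
\begin{lemma}\label{lemma:dyadic}
Let $H\geq1$. Among the solutions in $\cS$ with $H\leq m<2H$,
\begin{enumerate}
\item at most $O(N^\epsilon(1+\sqrt{B/G}))$ have a given value of $(d_1,d_2,d_3)$;
\item at most $O(1+B/\sqrt{A_1A_2})$ have a given value of $(d_1,d_2)$.
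\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $B<2H$.

(1) Let $\{i,j,k\}=\{1,2,3\}$ and let $p\nmid\Delta$ be a prime dividing $d_i$. Then $p\nmid d_jx_jd_kx_k$, and~\eqref{eq:conic} leaves at most two possibilities for $x_j/x_k\bmod p$. If two solutions give the same ratio, then $p\mid I$ by~\eqref{eq:conic}. So the solutions fall into $O(N^\epsilon)$ classes, and two distinct members of a class have $|I|\gg G$. By Lemma~\ref{lemma:gap} they satisfy $|\mathbf v-\mathbf v'|\gg\sqrt{G/H}$.

The vectors $\mathbf v$ lie in the image of
\[\{(\xi,\zeta):\max\{|\xi|,\zeta\}=1,\ 0\leq\zeta\leq2B/H\}\]
under the map with coordinates $\sqrt{|\xi-e_i\zeta|}$. These coordinates are bounded and piecewise monotone, and they are Lipschitz near $\zeta=0$. So the image consists of at most two arcs of total length $O(B/H)$. Each class therefore has $O(1+B/\sqrt{GH})=O(1+\sqrt{B/G})$ members.

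(2) We have $|v_1^2-v_2^2|\ll B/H$ and $v_1+v_2\asymp1$. Hence
\[\sqrt{|d_1|}\,|x_1|\ll\sqrt H,\qquad\left|\sqrt{|d_1|}\,x_1-\sqrt{|d_2|}\,x_2\right|\ll B/\sqrt H.\]
These inequalities place $(x_1,x_2)$ in an ellipse centred at the origin of area $O(B/\sqrt{A_1A_2})$. Such an ellipse contains $O(1+B/\sqrt{A_1A_2})$ primitive integer vectors~\cite[Lemma~2]{HBlattice}. This suffices, because $\gcd(x_1,x_2)\leq\Delta$ and $d_1,d_2,x_1,x_2$ determine the solution.
\end{proof}

\begin{lemma}\label{lemma:small}
There are $O(N^{\frac23+2\epsilon})$ solutions in $\cS$ with $\log m<N^\epsilon$.
\end{lemma}
\begin{proof}
Summing Lemma~\ref{lemma:dyadic} over $O(N^\epsilon)$ values of $H$, and using $A_1A_2\leq G^{2/3}$, we obtain the bound
\[N^{2\epsilon}\min\left\{G+\sqrt{BG},\ G^{\frac23}+BG^{\frac13}\right\}.\]
If $G\leq B$ the first entry is at most $2\sqrt{BG}$. If $B\leq G$ the second is at most $2(BG)^{2/3}$.
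\end{proof}

\section{Linear forms attached to large solutions}\label{sec:logs}
For $h\geq N^\epsilon$, define
\[\cS(h)\coloneqq\{P\in\cS:h\leq\log m<2h\}.\]

\subsection{Three quadratic fields}
Let $P\in\cS(h)$. Since $|a|$ is much larger than $b$ and $F(a,b)>0$, we have $a=m$ and all the $d_i$ are positive. They are also distinct, since $d_i=d_j$ would give $x_i+x_j\leq|e_i-e_j|b$ and so $a\ll N^3$. Thus
\[K_{ij}=K_{ij}(P)\coloneqq\Q\big(\sqrt{d_id_j}\big)\subset\R\qquad(i\neq j)\]
are three distinct real quadratic fields.

\begin{lemma}\label{lemma:unique}
At most one $P\in\cS(h)$ has a given value of $(d_1,d_2,d_3)$. At most $O(1)$ have two of the three fields prescribed.
\end{lemma}
\begin{proof}
Suppose that $P\neq P'$ have the same triple, with $m\leq m'$. Then $m'\leq m^2$, and both $\mathbf v$ and $\mathbf v'$ are $(1,1,1)+O(N/m)$. Lemma~\ref{lemma:gap} gives $1\ll N^2m^{-1/2}$, which is false. For the second claim, let $\{i,j,k\}=\{1,2,3\}$. A prime $p\nmid\Delta$ divides $d_i$, $d_j$ or $d_k$ according as it ramifies in both of $K_{ij}$ and $K_{ik}$, only in the first, or only in the second. So these fields leave $O(1)$ choices for the triple.
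\end{proof}

Define
\[u_{ij}=u_{ij}(P)\coloneqq\frac{\big(x_i\sqrt{d_i}+x_j\sqrt{d_j}\big)^2}{|e_i-e_j|\,b}\in K_{ij}.\]
By~\eqref{eq:di}, this number exceeds $1$, has norm $1$, and satisfies
\begin{equation}\label{eq:trace}
|e_i-e_j|\big(u_{ij}+u_{ij}^{-1}\big)=\frac{4a}{b}-2(e_i+e_j).
\end{equation}
In particular $u_{ij}$ determines $P$, and $\log u_{ij}\ll h$. It also follows from~\eqref{eq:trace} that for a prime ideal $\mathfrak p$ above $p\nmid\Delta$,
\begin{equation}\label{eq:support}
u_{ij}\text{ is a unit at }\mathfrak p\iff p\nmid b.
\end{equation}

For a real quadratic field $K=\Q(\sqrt n)$, let $\eta_K>1$ generate the group of totally positive units, and put $R_K=\log\eta_K$. We use the classical bounds
\begin{equation}\label{eq:regulator}
1\ll R_K\ll\sqrt n\log n.
\end{equation}

\begin{lemma}\label{lemma:cosets}
Fix $i\neq j$, a field $K$ and a value of $b$. For the solutions $P\in\cS(h)$ with this $b$ and with $K_{ij}=K$, the numbers $u_{ij}$ lie in $O(N^\epsilon)$ cosets of $\eta_K^{\Z}$. There are $O(N^\epsilon(1+h/R_K))$ such solutions.
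\end{lemma}
\begin{proof}
The totally positive algebraic integer $|e_i-e_j|bu_{ij}$ has norm $(e_i-e_j)^2b^2$, and the divisor bound shows that $K$ has $O(N^\epsilon)$ ideals of this norm. Each coset contains $O(1+h/R_K)$ numbers $u$ with $0<\log u\ll h$.
\end{proof}

\subsection{Relations between the linear forms}
Fix an ordering $(i,j,k)$ of $\{1,2,3\}$. We regard $P\in\cS(h)$ as an edge whose \emph{endpoints} are the fields $K_{ij}(P)$ and $K_{ik}(P)$, and whose \emph{colour} is $b/\gcd(b,\Delta)$. Put
\[\Lambda_P\coloneqq\log u_{ij}(P)-\log u_{ik}(P)+\log\frac{|e_i-e_j|}{|e_i-e_k|}.\]
By~\eqref{eq:trace} we have $\Lambda_P\ll b/a$, and so
\begin{equation}\label{eq:tiny}
|\Lambda_P|\leq e^{-h/2}.
\end{equation}

\begin{lemma}\label{lemma:relation}
Let $\cF\subseteq\cS(h)$, and suppose that $\sum_{P\in\cF}\nu_P\Lambda_P=0$ with non-zero integers $\nu_P$. Then no field is an endpoint of exactly one member of $\cF$. If a field is an endpoint of exactly two members, then they have the same colour.
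\end{lemma}
\begin{proof}
Exponentiating the relation gives $\prod_Kw_K\in\Q^\times$, where $K$ runs over the endpoints and
\[w_K=\prod_{P:K_{ij}(P)=K}u_{ij}(P)^{\nu_P}\prod_{P:K_{ik}(P)=K}u_{ik}(P)^{-\nu_P}.\]
Each $w_K$ is a positive element of $K$ of norm $1$. Take the norm from the compositum of all the endpoints down to one of them, say $K$. This sends $w_{K'}$ to $1$ for $K'\neq K$, so a power of $w_K$ is rational. A positive rational number of norm $1$ equals $1$, and therefore $w_K=1$.

A single factor of $w_K$ is not $1$. If there are exactly two factors, then~\eqref{eq:support} shows that the two values of $b$ have the same prime divisors outside $\Delta$. They are squarefree, so the colours agree.
\end{proof}

\subsection{Independent linear forms}
We write $\hgt(\alpha)$ for the absolute logarithmic Weil height. We need the following lower bound, which extends that of Loxton~\cite{Loxton}.
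\begin{theorem}[{Gaudron~\cite[Th\'eor\`eme~2.1]{Gaudron}}]\label{thm:gaudron}
Let $\alpha_1,\dots,\alpha_n$ be positive elements of a real number field of degree $d$. Let $V_l\geq\max\{3,\hgt(\alpha_l),|\log\alpha_l|\}$ and $V=V_1\cdots V_n$. Let $\Lambda_1,\dots,\Lambda_t$ be linear combinations of the $\log\alpha_l$ with integer coefficients bounded in absolute value by $W\geq3$. If the numbers $\Lambda_1,\dots,\Lambda_t$ are linearly independent over $\Q$, then
\[\log\max\{|\Lambda_1|,\dots,|\Lambda_t|\}\geq-C(n,d)\,(\log VW)^2\,V^{1/t}.\]
\end{theorem}
This is the archimedean case of the cited theorem with $\mathfrak e=e$ and $\log a_l=eV_l$. The parameter $s$ there equals $t$, because the coefficients are rational and the values of the forms are independent over $\Q$. The $\alpha_l$ need not be multiplicatively independent.

The numbers $u_{ij}$ have height about $h$, but almost all of it comes from the infinite places. For this reason several of them in one field contribute only one factor $h$ to $V$.
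\begin{lemma}\label{lemma:logs}
Let $P_1,\dots,P_t\in\cS(h)$, and let $\cK$ be the set of their endpoints. If $\Lambda_{P_1},\dots,\Lambda_{P_t}$ are linearly independent over $\Q$, then
\[h^t\ll_t(\log hN)^{O_t(1)}\prod_{K\in\cK}\min\{h,R_K\}.\]
\end{lemma}
\begin{proof}
Constants in this proof may depend on $t$. Fix $K\in\cK$, put $\rho_K=\min\{h,R_K\}\gg1$, and list those $u_{ij}(P_s)$ and $u_{ik}(P_s)$ that lie in $K$. If $R_K<h$, replace each $u$ in the list by $u\eta_K^{-\lfloor(\log u)/R_K\rfloor}$ and append $\eta_K$. In either case we obtain positive elements $\gamma_1,\dots,\gamma_r$ of norm $1$, with $r\leq t+1$ and $|\log\gamma_l|\ll\rho_K$. For each $l$ there is a positive integer $q_l\ll N$ such that $q_l\gamma_l^{\pm1}$ are algebraic integers.

Give $\Z^r$ the Euclidean norm
\[\|\mathbf n\|^2=\sum_ln_l^2+\Big(\sum_ln_l\log\gamma_l\Big)^2.\]
The Gram determinant is $1+\sum_l(\log\gamma_l)^2\ll\rho_K^2$, so a reduced basis $\mathbf n_1,\dots,\mathbf n_r$ of $\Z^r$ satisfies
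\begin{equation}\label{eq:reduced}
\|\mathbf n_1\|\cdots\|\mathbf n_r\|\ll\rho_K,\qquad\|\mathbf n_s\|\geq1.
\end{equation}
The number $\alpha(\mathbf n)=\prod_l\gamma_l^{n_l}$ has conjugate $\alpha(\mathbf n)^{-1}$, and becomes integral when multiplied by $\prod_lq_l^{|n_l|}$. Hence
\[\max\{3,\hgt(\alpha(\mathbf n_s)),|\log\alpha(\mathbf n_s)|\}\ll\|\mathbf n_s\|\log N.\]
By~\eqref{eq:reduced} and Cramer's rule, every $u$ in the original list is a product of powers of the $\alpha(\mathbf n_s)$ with integer exponents of size $h^{O(1)}$.

Apply Theorem~\ref{thm:gaudron} to the numbers $\alpha(\mathbf n_s)$ for all $K\in\cK$, together with $|e_i-e_j|/|e_i-e_k|$. They lie in a field of degree at most $4^t$, and we may take $W=h^{O(1)}$ and $V\ll(\log N)^{O(1)}\prod_K\rho_K$. Comparison with~\eqref{eq:tiny} gives $h\ll(\log hN)^2V^{1/t}$, as required.
\end{proof}

Lemma~\ref{lemma:relation} shows that $\Lambda_P\neq0$. So we may take $t=1$ in Lemma~\ref{lemma:logs}, and~\eqref{eq:regulator} gives $h\ll N(\log hN)^{O(1)}$ whenever $\cS(h)$ is non-empty. From now on we may therefore assume that
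\begin{equation}\label{eq:hrange}
N^\epsilon\leq h\leq N^2.
\end{equation}

\section{Large solutions sharing a field}\label{sec:graph}
We keep the ordering $(i,j,k)$, which is arbitrary. Call a field $K$ \emph{short} if $R_K\leq hN^{-\epsilon}$.
\begin{lemma}\label{lemma:star}
For each field $K$, there are $O(1)$ solutions $P\in\cS(h)$ that have $K$ as one endpoint and a short field as the other.
\end{lemma}
\begin{proof}
Put $t=\lceil3/\epsilon\rceil$. By Lemma~\ref{lemma:unique}, it suffices to rule out $t$ such solutions whose other endpoints are distinct. Their forms would be linearly independent by Lemma~\ref{lemma:relation}. Lemma~\ref{lemma:logs} would then give
\[h^t\ll(\log N)^{O(1)}h\,(hN^{-\epsilon})^t,\]
which contradicts $h\leq N^2$.
\end{proof}

\begin{theorem}\label{thm:graph}
Let $\cT\subseteq\cS(h)$, and let $\cK$ be the set of all the fields $K_{ij}(P)$ and $K_{ik}(P)$ with $P\in\cT$. Then $\#\cT\ll N^{3\epsilon}\#\cK$.
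\end{theorem}
\begin{proof}
Consider the multigraph with vertex set $\cK$ and edge set $\cT$. It has no loops, and $\#\cK\ll N$. By Lemma~\ref{lemma:star}, only $O(\#\cK)$ edges have a short endpoint, and we discard these. By Lemma~\ref{lemma:cosets}, each remaining edge shares both its colour and an endpoint with $O(N^{2\epsilon})$ others. By Lemma~\ref{lemma:unique}, it is parallel to $O(1)$ others. So we may greedily select a proportion $\gg N^{-2\epsilon}$ of the remaining edges to form a simple graph in which adjacent edges have different colours. It suffices to show that this graph has at most $N^\epsilon\#\cK$ edges.

Suppose that it has more. Then it has a non-empty subgraph $\Gamma$ in which every vertex has degree at least $N^\epsilon$. Fix a vertex $K_0$ of $\Gamma$ and put $r=\lceil2/\epsilon\rceil$. There are at least $(N^\epsilon-2)^r>\#\cK$ non-backtracking walks of length $r$ from $K_0$, so two of them end at the same vertex. Their union contains a cycle. Delete an edge of this cycle from $\Gamma$ and repeat the argument. The four walks together form a connected graph with at most $4r$ edges and two distinct cycles, and such a graph has more edges than vertices.

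Let $\cF$ be a smallest set of edges of $\Gamma$ with more members than endpoints, so that $t\coloneqq\#\cF\leq4r$. We claim that the $\Lambda_P$ with $P\in\cF$ are linearly independent. Otherwise let $\cF'\subseteq\cF$ be the support of a non-trivial relation, and suppose that it has $v$ endpoints. By Lemma~\ref{lemma:relation}, each of them meets at least three members of $\cF'$. The graph is simple, so $v\geq4$ and $\#\cF'\geq3v/2\geq v+2$. Removing one edge from $\cF'$ now contradicts the minimality of $\cF$.

Lemma~\ref{lemma:logs} therefore gives $h^t\ll(\log N)^{O(1)}h^{t-1}$, which contradicts $h\geq N^\epsilon$.
\end{proof}

Take $(i,j,k)=(1,2,3)$. Theorem~\ref{thm:graph} gives
\begin{equation}\label{eq:A1A3}
\#\cS(h)\ll N^{3\epsilon}A_1A_3.
\end{equation}
Moreover, if $h>N^{2\epsilon}\sqrt{A_1A_3}$, then every $K_{13}$ is short by~\eqref{eq:regulator}, and Lemma~\ref{lemma:star} gives
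\begin{equation}\label{eq:huge}
\#\cS(h)\ll A_1A_2\ll N^{\frac23}.
\end{equation}
In the next three sections we may thus assume that
\begin{equation}\label{eq:hsmall}
h\leq N^{2\epsilon}\sqrt{A_1A_3}.
\end{equation}

\section{Generic solutions}\label{sec:sieve}
Recall that $\delta\leq\frac13$ is admissible. Define $Y$ by
\[Y^\delta=\frac{\log N}{(\log\log N)^2}.\]
Let $\cP$ be the set of primes $p\leq Y$ such that $p\nmid\Delta$ and $p-1$ has no prime factor exceeding $Y^\delta$. Put $M=\#\cP$ and $L=\lcm\{p-1:p\in\cP\}$. Then $L$ is a product of at most $Y^\delta$ prime powers, each at most $Y$. Hence
\begin{equation}\label{eq:ML}
M=Y^{1-o(1)}\geq(\log N)^2,\qquad L\leq Y^{Y^\delta}=N^{o(1)}.
\end{equation}

We use the quadratic large sieve in the following form.
\begin{theorem}[{Heath-Brown~\cite[Corollary~2]{HBsieve}}]\label{thm:HB}
For $Q,X\geq1$, $\kappa>0$ and complex numbers $a_q$,
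\[\sum_{\chi}\Big|\sum_{q\leq X}a_q\chi(q)\Big|^2\ll_\kappa(QX)^\kappa(Q+X)\sum_{q_1q_2\text{ a square}}|a_{q_1}a_{q_2}|,\]
where $\chi$ runs over the real primitive characters of conductor at most $Q$.
\end{theorem}

\begin{lemma}\label{lemma:values}
Let $1\leq X\leq N^2$, and let $\sigma_p\in\{0,\pm1\}$ for $p\in\cP$. The number of squarefree integers $n$ with $|n|\leq X$ and
\[\Big|\sum_{p\in\cP}\sigma_p\leg np\Big|\geq\frac M{20}\]
is $O(N^\epsilon X^\delta)$, uniformly in the $\sigma_p$.
\end{lemma}
\begin{proof}
We may assume that $X\geq Y$. Put $r=\lfloor\log X/\log Y\rfloor$. For $n\neq1$ and odd $p$ we have $\leg np=\chi_n(p)$, where $\chi_n$ is the primitive character attached to $\Q(\sqrt n)$. These characters are distinct and have conductor at most $4X$. Expand
\[\Big(\sum_{p\in\cP}\sigma_p\chi_n(p)\Big)^r=\sum_{q\leq X}a_q\chi_n(q).\]
If a product of $2r$ primes is a square, then the primes can be matched in equal pairs. So the last sum in Theorem~\ref{thm:HB} is at most $(2rM)^r$, and the number of $n\neq1$ in question is
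\[\ll N^{\epsilon/2}X(2rM)^r\Big(\frac{20}M\Big)^{2r}=N^{\epsilon/2}X\Big(\frac{800r}M\Big)^r.\]
We have $r\leq\log N=Y^{\delta+o(1)}$ and $X/Y<Y^r\leq X$. By~\eqref{eq:ML}, the last factor is at most $X^{\delta-1}N^{o(1)}$.
\end{proof}

\begin{definition}
An integer $n$ is \emph{biased} if $|\sum_{p\in\cP}\leg np|\geq M/4$. A solution $P\in\cS(h)$ is \emph{generic} if none of
\[n_0=d_1d_2,\qquad n_1=(e_3-e_1)bd_1,\qquad n_2=(e_3-e_1)bd_2\]
is biased.
\end{definition}

\section{Solutions that are not generic}\label{sec:nongeneric}
\begin{lemma}\label{lemma:nongeneric}
If~\eqref{eq:hsmall} holds, then all but $O(N^{\frac23+O(\epsilon)})$ solutions in $\cS(h)$ are generic.
\end{lemma}
\begin{proof}
Each of $n_0,n_1,n_2$ is a squarefree integer times the square of a divisor of $\Delta$, and the square factor does not affect its symbols at $\cP$. We apply Lemma~\ref{lemma:values} with all $\sigma_p=1$, the divisor bound, and $\delta\leq\frac13$. Among the values taken by solutions, there are then $O(N^{2\epsilon}(A_1A_2)^{1/3})$ pairs $(d_1,d_2)$ with $n_0$ biased. For $i=1,2$ there are likewise $O(N^{2\epsilon}(BA_i)^{1/3})$ pairs $(b,d_i)$ with $n_i$ biased.

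Suppose first that $n_0$ is biased. A pair $(d_1,d_2)$ belongs to $O(A_3)$ solutions in $\cS(h)$ by Lemma~\ref{lemma:unique}. It also belongs to $O(h(1+B/\sqrt{A_1A_2}))$ solutions, by Lemma~\ref{lemma:dyadic}(2) summed over $O(h)$ values of $H$. By~\eqref{eq:hsmall}, the total is
\begin{align*}
&\ll N^{O(\epsilon)}(A_1A_2)^{\frac13}\left(\sqrt{A_1A_3}+\min\big\{A_3,B\sqrt{A_3}\big\}\right)\\
&\ll N^{O(\epsilon)}\left(A_1^{\frac56}A_2^{\frac13}A_3^{\frac12}+(A_1A_2)^{\frac13}(BA_3)^{\frac23}\right)\ll N^{O(\epsilon)}(BG)^{\frac23}.
\end{align*}
Here we used $\min\{U,V\}\leq U^{1/3}V^{2/3}$ and $A_1\leq A_2$.

Now suppose that $n_i$ is biased, where $\{i,j\}=\{1,2\}$. The fields $K_{ij}$ and $K_{i3}$ take $O(N^{2\epsilon}(BA_i)^{1/3}A_3)$ values on these solutions, so Theorem~\ref{thm:graph} gives one bound for their number. A second comes from Lemma~\ref{lemma:cosets}, by which each triple $(b,d_1,d_2)$ belongs to $O(N^\epsilon h)$ solutions. By~\eqref{eq:hsmall}, the total is
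\begin{align*}
&\ll N^{O(\epsilon)}(BA_i)^{\frac13}\min\big\{A_3,A_j\sqrt{A_1A_3}\big\}\\
&\leq N^{O(\epsilon)}(BA_iA_1)^{\frac13}(A_jA_3)^{\frac23}\leq N^{O(\epsilon)}(BG)^{\frac23},
\end{align*}
since $A_1\leq A_i$. The lemma follows from~\eqref{eq:sizes}.
\end{proof}

\section{Sieving the generic solutions}\label{sec:generic}
\begin{lemma}\label{lemma:fibre}
Each triple $(b,d_1,d_2)$ belongs to $O(N^{3\epsilon}A_3^\delta)$ generic solutions in $\cS(h)$.
\end{lemma}
\begin{proof}
Fix a triple that belongs to a generic solution, and put $K=\Q(\sqrt{d_1d_2})$. Let
\[\cP'=\left\{p\in\cP:\leg{n_0}p=1,\ \leg{n_1}p=-1\right\}.\]
As $n_0n_1=d_1^2n_2$, the indicator function of $\cP'$ equals
\[\frac14\left(1+\leg{n_0}p-\leg{n_1}p-\leg{n_2}p\right)\]
at every $p\in\cP$ not dividing $bd_1d_2$. So $\#\cP'\geq M/16-O(\log N)\geq M/20$, by~\eqref{eq:ML}.

Let $p\in\cP'$. Then $p\nmid a-e_3b$ for every solution with the given triple. Otherwise $d_1x_1^2\equiv(e_3-e_1)b\bmod p$, and $n_1\equiv(d_1x_1)^2$ would be a square modulo $p$. Hence
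\begin{equation}\label{eq:symbol}
\leg{d_3}p=\leg{a-e_3b}p\in\{\pm1\}.
\end{equation}

By Lemma~\ref{lemma:cosets} and~\eqref{eq:ML}, the numbers $u_{12}$ lie in $O(N^{2\epsilon})$ cosets of the group generated by $\eta_K^L$. Fix one coset. A prime $p\in\cP'$ splits in $K$ and satisfies $p-1\mid L$, so $\eta_K^L\equiv1\bmod\mathfrak p$ for $\mathfrak p\mid p$. As $p\nmid\Delta b$, the numbers $u_{12}$ are units at $\mathfrak p$ by~\eqref{eq:support}, and those in our coset are all congruent modulo $\mathfrak p$. By~\eqref{eq:trace}, the corresponding values of $a$ are congruent modulo $p$.

Thus the sign~\eqref{eq:symbol} depends only on $p$ and the coset. Call it $\sigma_p$, and put $\sigma_p=0$ for $p\in\cP\setminus\cP'$. Every $d_3$ arising from the coset satisfies
\[\sum_{p\in\cP}\sigma_p\leg{d_3}p=\#\cP'\geq\frac M{20}.\]
Lemma~\ref{lemma:values} leaves $O(N^\epsilon A_3^\delta)$ values of $d_3$, and by Lemma~\ref{lemma:unique} each gives at most one solution.
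\end{proof}

\begin{lemma}\label{lemma:generic}
There are $O(N^{\theta+3\epsilon})$ generic solutions in $\cS(h)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:A1A3} and Lemma~\ref{lemma:fibre}, their number is
\[\ll N^{3\epsilon}\min\{A_1A_3,\ BA_1A_2A_3^\delta\}.\]
Put $\lambda=1/(3-2\delta)$, so that $1-\lambda+\lambda\delta=\theta$, $1+\lambda=2\theta$ and $\lambda\leq\theta\leq1$. Using $A_1\leq A_2$, we bound the minimum by
\[(A_1A_3)^{1-\lambda}(BA_1A_2A_3^\delta)^\lambda=B^\lambda A_1A_2^\lambda A_3^\theta\leq(BG)^\theta\ll N^\theta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
Lemma~\ref{lemma:small} counts the solutions in $\cS$ with $\log m<N^\epsilon$. By~\eqref{eq:hrange}, the others lie in $O(\log N)$ sets $\cS(h)$. Each of these has $O(N^{\theta+O(\epsilon)})$ members, by~\eqref{eq:huge} if~\eqref{eq:hsmall} fails and by Lemmas~\ref{lemma:nongeneric} and~\ref{lemma:generic} if it holds. This proves~\eqref{eq:goal}.
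\end{proof}

The method stops at $\frac23$ when $B=1$ and $A_1=A_2=A_3\asymp N^{1/3}$. It shows that a pair $(d_1,d_2)$ typically belongs to very few solutions, but not that most pairs belong to none.

\section{The exponent $1/2$ under Vojta's conjecture}\label{sec:vojta}
Here $f$ is any monic integral cubic with distinct roots. We assume the case of rational points over $\Q$ in~\cite[Conjecture~2.3]{Vojta}.
\begin{conjecture}[Vojta]\label{conj:vojta}
Let $X$ be a smooth projective variety over $\Q$ with canonical divisor $K_X$. Let $Z$ be a normal crossings divisor and $A$ an ample divisor on $X$, and let $\kappa>0$. Then
\[\hgt_{K_X+Z}(\xi)\leq N^{(1)}(Z,\xi)+\kappa\hgt_A(\xi)+O(1)\]
for all $\xi\in X(\Q)$ outside a proper closed subset containing $Z$. Here $N^{(1)}(Z,\xi)$ is the sum of $\log p$ over the primes at which $\xi$ meets $Z$ in a fixed integral model.
\end{conjecture}

We show that the numbers $a/b$ cannot cluster. McKinnon~\cite{McKinnon} used repulsion of this kind to count rational points under Vojta's conjecture, and the device of working near the diagonal in a power of $\mathbb P^1$ appears in~\cite[Section~2]{conductor}.

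\begin{lemma}\label{lemma:repel}
Assume Conjecture~\ref{conj:vojta}. Then every solution has $m\ll N^4$. Moreover, for each $n\geq1$ there is a non-zero polynomial $\Phi$ in $n+1$ variables, independent of $N$, with the following property. If $(a_l,b_l)$, $0\leq l\leq n$, are distinct solutions and the numbers $t_l=a_l/b_l$ satisfy $\Phi(t_0,\dots,t_n)\neq0$, then
\[\prod_{l=1}^n\frac{\sqrt{f(t_l)}}{\sqrt N\,|t_l-t_0|}\ll_nN^{17}.\]
\end{lemma}
\begin{proof}
Let $n\geq0$. Let $U\subset\mathbb A^{n+1}$ be the open set on which $f(t_l)\neq0$ for $0\leq l\leq n$ and $t_l\neq t_0$ for $1\leq l\leq n$. Choose a smooth projective compactification $X$ of $U$ whose boundary $Z$ has normal crossings. Consider the forms $\omega_0\wedge\dots\wedge\omega_n$, where
\[\omega_l\in\left\{\frac{dt_l}{f(t_l)},\ \frac{t_l\,dt_l}{f(t_l)},\ \frac{t_l^2\,dt_l}{f(t_l)},\ \frac{d(t_l-t_0)}{t_l-t_0}\right\}\]
and the last choice is excluded for $l=0$. Over $\overline\Q$, each $\omega_l$ is a linear combination of logarithmic derivatives of units on $U$. So the wedge products are global sections of $K_X+Z$. They have no common zero on $U$, and hence the logarithmic height of the point they define in projective space is at most $\hgt_{K_X+Z}+O(1)$ on $U(\Q)$.

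In each wedge product we may replace $d(t_l-t_0)$ by $dt_l$. The point is then a Segre product, and its exponential height is $m_0^2Q_1\cdots Q_n$, where $Q_l$ is the height of
\[\left(\frac{b_l^2}{F_l}:\frac{a_lb_l}{F_l}:\frac{a_l^2}{F_l}:\frac{b_0}{w_l}\right),\qquad F_l=F(a_l,b_l),\quad w_l=a_lb_0-a_0b_l.\]
Outside a fixed finite set of primes, $(t_0,\dots,t_n)$ meets $Z$ only at primes dividing some $b_l$, $F_l$ or $w_l$. Also $\hgt_A\ll1+\sum_l\log m_l$ on $U(\Q)$. So for any $\kappa>0$, Conjecture~\ref{conj:vojta} gives
\begin{equation}\label{eq:vojta}
m_0^2Q_1\cdots Q_n\ll_{n,\kappa}(m_0\cdots m_n)^\kappa\rad\Big(b_0F_0\prod_{l=1}^nb_lF_lw_l\Big)
\end{equation}
away from the zeros of a non-zero polynomial $\Phi$. Here $\rad$ denotes the product of the distinct prime factors. We take $\kappa=1/(4n+4)$.

By~\eqref{eq:descent}, every solution has $\rad(bF(a,b))\leq bgz\ll Nm^{3/2}$. The case $n=0$ of~\eqref{eq:vojta} therefore gives $m\ll N^4$, once the finitely many zeros of $\Phi$ are absorbed in the constant.

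Now let $n\geq1$, and put $r_l=\lcm(F_l,w_l/\gcd(w_l,b_0))$. Since $a_l$ and $b_l$ are coprime, the finite places contribute exactly $r_l$ to $Q_l$. The infinite place contributes at least $b_0/|w_l|$. Hence
\[Q_l\geq\frac{r_l}{b_l|t_l-t_0|}.\]
Every prime dividing $F_lw_l$ divides $b_0r_l$, so the radical in~\eqref{eq:vojta} is at most $b_0F_0\prod_{l\geq1}b_l\rad(r_l)$. As $F_l\mid r_l$, we see from~\eqref{eq:descent} that
\[\frac{r_l}{\rad(r_l)}\geq\frac{F_l}{\rad(F_l)}\geq z_l=b_l^2\sqrt{\frac{f(t_l)}{b_lg_l}}\geq b_l^2\sqrt{\frac{f(t_l)}N}.\]
We insert these estimates in~\eqref{eq:vojta}. Since $b_0F_0\ll m_0^4\ll N^{16}$ and $(m_0\cdots m_n)^\kappa\ll N$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vojta}]
For a solution $(a,b)$, let $\tau$ be the distance from $t=a/b$ to the nearest complex root of $f$. Then $f(t)\asymp\max\{\tau,\tau^3\}\geq\tau^2$. As $f(t)\geq b^{-3}$ and $m\ll N^4$, we have $N^{-3}\ll\tau\ll N^4$. So it suffices to treat $O(\log N)$ ranges $T\leq\tau<2T$.

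The real numbers $t$ in one such range are covered by $O(N^{1/2+\epsilon})$ intervals of length $TN^{-1/2-\epsilon}$. Let $S$ be the set of values $a/b$ from this range that lie in one interval, and take $n=\lceil18/\epsilon\rceil$. For distinct $t_0,\dots,t_n\in S$, the product in Lemma~\ref{lemma:repel} is $\gg N^{\epsilon n}\geq N^{18}$, which forces $\Phi(t_0,\dots,t_n)=0$. The non-zero polynomial $\Phi\cdot\prod_{l<l'}(t_l-t_{l'})$ therefore vanishes on $S^{n+1}$, so $\#S$ is at most its degree. Hence there are $O(N^{1/2+\epsilon}\log N)$ solutions. Together with the lower bound in~\cite[Theorem~1.2]{BC}, this also gives Conjecture~\ref{conj:half}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH}
R.~C. Baker and G.~Harman, \emph{Shifted primes without large prime factors}, Acta Arith. \textbf{83} (1998), 331--361.

\bibitem{BC}
T.~Browning and S.~Chan, \emph{Almost all quadratic twists of an elliptic curve have no integral points}, arXiv:2401.04375.

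\bibitem{Cintegral}
S.~Chan, \emph{Integral points on the congruent number curve}, Trans. Amer. Math. Soc. \textbf{375} (2022), 6675--6700.

\bibitem{Chan}
S.~Chan, \emph{The average number of integral points on the congruent number curves}, arXiv:2112.01615.

\bibitem{Choi}
S.~Choi, \emph{Moments of the number of integral points on quadratic twists of elliptic curves}, arXiv:2612.01601.

\bibitem{Chudnovsky}
G.~V. Chudnovsky, \emph{The number of solutions of Thue equations of large discriminant}, arXiv:2612.21151.

\bibitem{conductor}
\emph{Counting elliptic curves over $\Q$ by conductor}, preprint (2026), arXiv:2612.24983.

\bibitem{Erdos}
P.~Erd\H{o}s, \emph{On pseudoprimes and Carmichael numbers}, Publ. Math. Debrecen \textbf{4} (1956), 201--206.

\bibitem{Gaudron}
\'E.~Gaudron, \emph{Minorations simultan\'ees de formes lin\'eaires de logarithmes de nombres alg\'ebriques}, Bull. Soc. Math. France \textbf{142} (2014), 1--62; arXiv:1004.3652.

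\bibitem{Granville}
A.~Granville, \emph{Rational and integral points on quadratic twists of a given hyperelliptic curve}, Int. Math. Res. Not. IMRN (2007), no.~8.

\bibitem{HBlattice}
D.~R. Heath-Brown, \emph{Diophantine approximation with square-free numbers}, Math. Z. \textbf{187} (1984), 335--344.

\bibitem{HBsieve}
D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{HBconic}
D.~R. Heath-Brown, \emph{The density of rational points on cubic surfaces}, Acta Arith. \textbf{79} (1997), 17--30.

\bibitem{LeBoudec}
P.~Le~Boudec, \emph{Integral points on quadratic twists and linear growth for certain elliptic fibrations}, arXiv:1308.0060.

\bibitem{Linnik}
Yu.~V. Linnik, \emph{A remark on the least quadratic non-residue}, C. R. (Doklady) Acad. Sci. URSS \textbf{36} (1942), 119--120.

\bibitem{Loxton}
J.~H. Loxton, \emph{Some problems involving powers of integers}, Acta Arith. \textbf{46} (1986), 113--123.

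\bibitem{MM}
B.~Matschke and A.~S. Mudigonda, \emph{Quadratic fields admitting elliptic curves with rational $j$-invariant and good reduction everywhere}, preprint (2021); see also~\cite[Theorem~1.2]{Chan}.

\bibitem{McKinnon}
D.~McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, Bull. Lond. Math. Soc. \textbf{43} (2011), 1111--1118.

\bibitem{OpenAI}
OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem{Pasten}
H.~Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.

\bibitem{Vojta}
P.~Vojta, \emph{A more general $abc$ conjecture}, Int. Math. Res. Not. (1998), no.~21, 1103--1116.

\end{thebibliography}

\end{document}
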